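\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\ui}{\mathbf u_\infty}
\newcommand{\ub}{\bar{\mathbf u}_\kappa}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\fT}{\mathfrak T}
\newcommand{\sM}{\mathsf M}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

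\begin{document}

\title[Shock-free transonic flows]{Shock-free transonic flows past arbitrary nearly circular obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Transonic flows, circulatory flow, slip condition, hodograph transformation, small divisors, Nash--Moser iteration.}
\subjclass[2020]{76H05, 35M12, 35Q31, 37K55.}

\begin{abstract}
We study the structural stability of the transonic circulatory flow round a circular cylinder when the wall is deformed and stays impermeable. For every smooth obstacle close to a disk and every small velocity at infinity, we prove that the steady compressible Euler equations have a smooth, locally unique, irrotational transonic solution for all values of the circulation in a set of nearly full measure. Shock-free transonic flows therefore exist past an open set of prescribed profiles. This contrasts with Morawetz's non-existence theorem for flows with a supersonic pocket; in our flows the supersonic region surrounds the obstacle. Some values of the circulation must be excluded, since the stability estimate fails on a dense set of them. The obstruction is a small divisor problem created by the repeated reflection of Mach lines between the wall and the sonic curve. We overcome it by a Nash--Moser iteration in the hodograph plane.
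\end{abstract}

\maketitle

\section{Introduction and main results}

The question addressed here is whether a steady transonic flow past a prescribed solid body can be free of shocks. Let $\mc O\subset\R^2$ be a smooth compact obstacle and $\Omega=\R^2\setminus\mc O$. For a polytropic gas with pressure $p=\rho^\gamma/\gamma$, $\gamma>1$, the steady irrotational Euler flows in $\Omega$ are, in suitable units, the solutions of
\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \curl\bu=0,\qquad \rho=\rho(q)=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{\frac1{\gamma-1}},\quad q=|\bu|.
\end{equation}
The sound speed is $c=\rho^{(\gamma-1)/2}$ and the Mach number is $M=q/c$. The system is elliptic for $q<q_c$ and hyperbolic for $q_c<q<\hat q$, where
\[
q_c=\sqrt{2/(\gamma+1)},\qquad \hat q=\sqrt{2/(\gamma-1)} .
\]
We impose the slip condition, and prescribe the velocity at infinity and the circulation:
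\begin{equation}\label{bc}
\bu\ \text{ is tangent to }\p\mc O,\qquad \lim_{|x|\to\infty}\bu(x)=\ui,\qquad \oint_{\p\mc O}\bu\cdot dx=2\pi\kappa .
\end{equation}

When $\mc O$ is the unit disk, $\ui=0$ and $0<\kappa<\hat q$, a solution is the circulatory flow \cite{Ta,CF}
\begin{equation}\label{vortex}
\ub(x)=\kappa\frac{x^\perp}{|x|^2},\qquad x^\perp=(-x_2,x_1).
\end{equation}
For $q_c<\kappa<\hat q$ it is supersonic in $1\le|x|<\kappa/q_c$ and subsonic in $|x|>\kappa/q_c$. This is our background flow. It is the member with zero radial velocity of the family of spiral flows considered in \cite{WXY,KW,WY}, and it is the only member for which the cylinder is a solid wall.

We describe the obstacle by its support function. Let $\T=\R/2\pi\mathbb Z$, $\bn(\theta)=(\cos\theta,\sin\theta)$ and $\btau(\theta)=\bn(\theta)^\perp$. For $h\in C^\infty(\T)$ close to $1$ in $C^2$, let $\mc O_h$ be the convex body bounded by
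\begin{equation}\label{wall}
x_h(\theta)=h(\theta)\bn(\theta)+h'(\theta)\btau(\theta).
\end{equation}
Its outer normal at $x_h(\theta)$ is $\bn(\theta)$. Every small smooth deformation of the unit disk has this form. For vector fields on $\Omega$ we use the norm
\[
\|\mathbf w\|_*=\sum_{j=0}^{10}\ \sup_{x\in\Omega}|x|^{1+j}|\nabla^j\mathbf w(x)| .
\]

\begin{theorem}\label{main}
There is an absolute integer $k_0$ with the following property. Given $\gamma>1$, a compact interval $I\subset(q_c,\hat q)$ and $\delta>0$, there are positive constants $\ve_0,\delta_0,C$ such that for every $h\in C^\infty(\T)$ and every $\ui\in\R^2$ with
\[
\ve:=\|h-1\|_{C^{k_0}}+|\ui|\le\ve_0
\]
there is a compact set $\mc C=\mc C(h,\ui)\subset I$ with $|I\setminus\mc C|\le\delta$ for which the following holds. For each $\kappa\in\mc C$, the problem \eqref{euler}--\eqref{bc} with $\mc O=\mc O_h$ has a solution $\bu\in C^\infty(\overline\Omega)$ satisfying
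\begin{equation}\label{mainest}
\|\bu-\ui-\ub\|_*\le C\ve .
\end{equation}
It is the only smooth solution with $\|\bu-\ui-\ub\|_*\le\delta_0$. Its sonic points form a smooth closed curve surrounding $\mc O_h$. The flow is supersonic on the wall and between the wall and this curve, and subsonic outside the curve.
\end{theorem}

No symmetry, analyticity or compatibility condition is imposed on the obstacle, and the Mach number on the wall may be arbitrarily large. The second result shows that $\mc C$ cannot be replaced by $I$, or by any fixed subinterval of $I$.

\begin{theorem}\label{res}
There is a countable dense subset of $(q_c,\hat q)$ such that each $\kappa$ in it has the following property. There are an integer $n\ge2$ and $c_1,\epsilon_1>0$ such that, for $\ui=0$, $h=1+\epsilon\cos n\theta$ and $0<\epsilon<\epsilon_1$, the problem \eqref{euler}--\eqref{bc} has no smooth solution with $\|\bu-\ub\|_*\le c_1\sqrt\epsilon$.
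\end{theorem}

\begin{remark}
A dilation by $R$ preserves \eqref{euler} and $\ui$, and multiplies the circulation by $R$. One may therefore fix both $\kappa$ and a small $\ui$. Theorem \ref{main} then gives a smooth transonic flow past $R\,\mc O_h$ for every nearly circular shape $h$ and all sizes $R$ with $\kappa/R\in\mc C$.
\end{remark}

\begin{remark}
The theorem also produces flows with vorticity. Let $\psi$ be the stream function of $\bu$, and let $f_1>0$ and $f_2$ be smooth functions. By the substitution principle of Munk and Prim \cite{MP}, the velocity $(f_1(\psi)\bu,f_2(\psi))$, the density $\rho/f_1(\psi)^2$ and the pressure $p$ solve the three-dimensional full Euler system outside the solid cylinder $\mc O_h\times\R$.
\end{remark}

Subsonic flows past a given profile were constructed by Shiffman \cite{Sh} and Bers \cite{Be54}, and subsonic perturbations of \eqref{vortex} by Cui and Li \cite{CL}. Smooth transonic flows past profiles are known from the hodograph method \cite{Li,BGK}, but there the profile is an output of the construction. Whether such flows exist for profiles given in advance was the subject of the transonic controversy; see \cite{Be58}. Morawetz \cite{Mo} proved that a smooth flow with a supersonic pocket attached to a profile does not in general survive a perturbation of the profile. Since then, shock-free flows past bodies have been regarded as exceptional, and existence theory has turned to weak solutions \cite{CSW,CGS}. Theorem \ref{main} does not contradict Morawetz's theorem, because our sonic curve does not meet the wall. It shows that for flows of this type the situation is reversed: every nearby profile is admissible. To our knowledge it is the first existence theorem for smooth transonic flow past an open set of obstacles, and it is new even for the disk when $\ui\ne0$. The linear resonance behind Theorem \ref{res} is classical; see Manwell \cite{Ma}.

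Earlier stability theorems for smooth transonic flows concern problems in which gas is allowed to cross the boundary of the supersonic region. For nozzles we refer to Kuz'min \cite{Ku}, Wang and Xin \cite{WaX}, and Weng and Xin \cite{WX}. For spiral flows between two cylinders, Weng, Xin and Yuan \cite{WXY} treated planar and axisymmetric perturbations. Ke and Weng \cite{KW}, whose paper is the starting point of this one, treated helical perturbations with a step below a critical value. Weng and Yang \cite{WY} recently removed all symmetry assumptions, and also found oblique boundary conditions for which stability fails, in the spirit of Theorem \ref{res}. The results of \cite{KW,WY} require a nonzero radial velocity. The irrotational result of \cite{WXY} does cover \eqref{vortex} in an annulus. It prescribes on the inner circle the combination $U_1-l_0U_2$ of the radial and angular velocities, with $|l_0|\ge\sqrt{M^2-1}$. The solid wall corresponds to $l_0=0$, the centre of the excluded interval.

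The energy methods of those papers cannot reach the solid wall. A Mach line leaving the wall is reflected at the sonic curve and returns to the wall, and this repeats forever without dissipation. The return map is a circle diffeomorphism, and small divisors appear, as they do in the Dirichlet problem for the wave equation studied by John \cite{Jo} and Arnold \cite{Ar}. Here the diffeomorphism depends on the unknown flow, and the reflection at the sonic curve is nonlocal.

Our proof has three ingredients. First, the support function of a streamline is a critical value, with respect to the speed, of a solution of a linear hodograph equation. This reduces the problem to two equations on a circle. Second, we parametrize the unknown hodograph image of the wall so that the return map is always a fixed Diophantine rotation, and we let the circulation vary. The linearized system is then triangular up to terms proportional to the error. Third, we reduce its main block to constant coefficients modulo a smoothing remainder. This last step follows the method of Iooss, Plotnikov and Toland \cite{IPT} and Baldi \cite{Ba}. The iteration with an approximate inverse goes back to Moser \cite{Mos} and Zehnder \cite{Ze}.

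Section 2 describes the hodograph solutions near the background flow and reduces the problem to the wall. Section 3 solves the reduced problem and proves the two theorems.

\section{Some properties of the background flow in the hodograph plane}

We write $\|\cdot\|_s$ for the norm of $H^s(\T)$, and $a_n$ for the Fourier coefficients of $a$. Constants in this section depend only on $\gamma$, $I$ and the order of differentiation.

\subsection{The hodograph equations}
Let $m(q)=\rho q$. Then $q\rho'/\rho=-M^2$ and $m'=\rho(1-M^2)$. We take the velocity $\bu=q\btau(\theta)$ as the independent variable, write $x=X\bn(\theta)+Y\btau(\theta)$, and put
\[
\sM(\bu)=D_{\bu}(\rho\bu)=m'\,\btau\otimes\btau+\rho\,\bn\otimes\bn .
\]
A \emph{hodograph solution} is a pair of smooth functions $(x,\Psi)$ of $\bu$ with
\begin{equation}\label{hod}
\nabla\Psi=\sM x^\perp,\qquad \dv x^\perp=0 .
\end{equation}
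For $q>0$ this linear system reads
\begin{equation}\label{hodpolar}
\Psi_q=m'X,\qquad \Psi_\theta=mY,\qquad (qX)_q+Y_\theta=0,\qquad (mY)_q=m'X_\theta ,
\end{equation}
the last equation being a consequence of the first two. For $q<q_c$ it is equivalent to the elliptic equation $\dv(\sM^{-1}\nabla\Psi)=0$.

The second equation in \eqref{hod} says that the form $\bu\cdot dx$ is closed. The first says that $\psi:=mX-\Psi$ satisfies $d\psi=\rho\bu\cdot dx^\perp$. Hence, wherever $\bu\mapsto x$ is a diffeomorphism, its inverse solves \eqref{euler} with stream function $\psi$, and conversely. The circulation $\oint\bu\cdot dx=-\oint x\cdot d\bu$ equals the flux of $x^\perp$ through the corresponding curve in the $\bu$-plane. The flow \eqref{vortex} corresponds to
\[
x^\perp=\kappa\,\bu/|\bu|^2,\qquad \Psi=\kappa\Psi^0(q)+\text{const},\qquad \Psi^0(q)=\int\frac{m'}q\,dq .
\]

Our main unknown is $H=\Psi/m$. By \eqref{hodpolar},
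\begin{equation}\label{H}
H_q=\frac{m'}m(X-H),\qquad H_\theta=Y .
\end{equation}
For $q>q_c$ we use the Prandtl--Meyer angle $t$ in place of $q$:
\[
\beta=\sqrt{M^2-1},\qquad t=\nu(q)=\int_{q_c}^q\frac{\beta}{q}\,dq,\qquad \Lambda=\frac{(\rho\beta)^{1/2}}m .
\]
We regard $q,m,\beta,\Lambda,\Psi^0$ as functions of $t$ when convenient. Since $m'=-\rho\beta^2$, we have $m_t=-\beta m$, and \eqref{hodpolar} gives $\rho\beta\,\p_t(\Psi_t/(\rho\beta))=\Psi_{\theta\theta}$. Thus $W=H/\Lambda$ satisfies
\begin{equation}\label{wave}
W_{tt}-W_{\theta\theta}+V(t)W=0,\qquad V=-(\rho\beta)^{1/2}\p_t^2\big((\rho\beta)^{-1/2}\big).
\end{equation}

Let $J=\nu(I)$. Fix a compact interval $J_1\subset\nu((q_c,\hat q))$ containing $J$ in its interior, and let $q_2=q(\max J_1)$. Let $q_1<q_c$ be the speed at which $M^2=3/4$.

\subsection{Regular solutions}
For $n\ge1$ the equation
\begin{equation}\label{ode}
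(m\Phi')'=n^2\frac{m'}q\Phi
\end{equation}
has exponents $\pm n$ at $q=0$. Let $\Phi_n$ be the solution which equals $q^n$ times an analytic function of $q^2$ near $0$; it will be normalized below. Note that $\Phi_1$ is a multiple of $q$. For $n\ne0$ the formulas
\begin{equation}\label{modes}
\Psi=m\Phi_{|n|}'e^{in\theta},\qquad X=\frac{n^2}q\Phi_{|n|}e^{in\theta},\qquad Y=in\Phi_{|n|}'e^{in\theta}
\end{equation}
define a hodograph solution. It is smooth at $\bu=0$, because $x=\nabla(in\Phi_{|n|}e^{in\theta})$. For $n=0$ we take $\Psi=1$, $x=0$. On $J_1$ these solutions have $H=\Lambda w_{|n|}(t)e^{in\theta}$, where
\[
w_0=(\rho\beta)^{-1/2},\qquad w_n=\Phi_n'/\Lambda\quad(n\ge1),\qquad \p_t^2w_n+(n^2+V)w_n=0 .
\]
The next lemma is a form of the classical asymptotics of Chaplygin's functions; compare \cite{Li}.

\begin{lemma}\label{lemmodes}
We have $n/2\le q\Phi_n'/\Phi_n\le n$ on $(0,q_1]$. The functions $\Phi_n$ can be normalized so that $|\Phi_n|+|\Phi_n'|\le C$ on $[q_1,q_2]$ and, for $n\ge1$ and $t\in J_1$,
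\begin{equation}\label{asym}
w_n(t)=\cos\Big(nt+\frac\pi4\Big)-\frac{b(t)}n\sin\Big(nt+\frac\pi4\Big)+r_n(t),\qquad |\p_t^kr_n|\le C_kn^{k-2},
\end{equation}
with a smooth real function $b$ independent of $n$. Moreover, for some $c_0>0$,
\begin{equation}\label{lower}
w_n^2+n^{-2}(\p_tw_n)^2\ge c_0^2\qquad\text{on }J_1,\quad n\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\Phi_n>0$ for small $q$. By \eqref{ode}, $\Phi_n$ and $m\Phi_n'$ are positive and increasing on $(0,q_c]$. The function $\varrho=q\Phi_n'/\Phi_n$ satisfies $\varrho(0)=n$ and
\[
q\varrho'=n^2-\varrho^2+M^2(\varrho-n^2).
\]
On $(0,q_1]$ the right side is negative if $\varrho>n$ and positive if $\varrho=n/2$. This proves the first claim.

In the variable $\varsigma=\int dq/m$, equation \eqref{ode} becomes $\Phi_{\varsigma\varsigma}=n^2\rho^2(1-M^2)\Phi$. On $[q_1,q_2]$ it has one turning point, at $q_c$, and this is simple. Let $\zeta$ be the smooth variable with $\zeta\zeta_\varsigma^2=\rho^2(1-M^2)$, so that $\frac23(-\zeta)^{3/2}=t$ for $q>q_c$. By \cite[Chapter 11, Theorem 7.1]{Ol} there is a solution
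\[
\Phi_n^A=f_0\Big\{(1+n^{-2}f_1)\,\mathrm{Ai}(n^{2/3}\zeta)+n^{-4/3}f_2\,\mathrm{Ai}'(n^{2/3}\zeta)+e_n\Big\}
\]
on $[q_1,q_2]$. Here $f_0>0$, $f_1$, $f_2$ are smooth and independent of $n$, and $e_n$, $n^{-2/3}\p_\zeta e_n$ are $O(n^{-3})$ times the envelopes of $\mathrm{Ai}$, $\mathrm{Ai}'$ at $n^{2/3}\zeta$. There is a second solution $\Phi_n^B$ of the same form with $\mathrm{Bi}$ in place of $\mathrm{Ai}$.

It suffices to treat large $n$. Write $\Phi_n=\alpha_n\Phi_n^A+\alpha_n'\Phi_n^B$. We have
\[
0<\Phi_n(q_1)<\Phi_n(q_c)\le C(|\alpha_n|+|\alpha_n'|),\qquad |\Phi_n^A(q_1)|\le C,\qquad \Phi_n^B(q_1)\ge e^{n/C}.
\]
Hence $\alpha_n'/\alpha_n$ is exponentially small. Normalize $\alpha_n=\sqrt\pi\,n^{-5/6}$. Then $\Phi_n$ and $\Phi_n'$ are uniformly bounded on $[q_c,q_2]$, and by monotonicity on $[q_1,q_c]$. The expansions of $\mathrm{Ai}$ and $\mathrm{Ai}'$ at $-\infty$ give
\[
w_n=\re\big\{e^{i(nt+\pi/4)}(1+B(t)/n)\big\}+O(n^{-2})\qquad\text{on }J_1,
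\]
with a smooth complex function $B$. Multiply the equation for $w_n$ by $\varphi(t)e^{-i(nt+\pi/4)}$, where $\varphi$ is a test function, integrate by parts and let $n\to\infty$. This gives $2iB'+V=0$, so $\re B$ is constant. After dividing $\Phi_n$ by $1+\re B/n$ we may assume $B=ib$. We obtain \eqref{asym} with $k=0$, and
\[
\p_t^2r_n+(n^2+V)r_n=n^{-1}(b''+Vb)\sin(nt+\pi/4).
\]
This equation gives the bound for $k=2$. The case $k=1$ follows by interpolation, and $k\ge3$ by differentiation. Finally, \eqref{lower} follows from \eqref{asym} for large $n$, and from uniqueness for the differential equation for each remaining $n$.
\end{proof}

For real $a\in C^\infty(\T)$, let $(x[a],\Psi[a])$ be the sum of the above solutions with coefficients $a_n$. Its function $H$ is
\[
\mc H[a](t,\theta)=\Lambda(t)\sum_{n\in\mathbb Z}a_nw_{|n|}(t)e^{in\theta}.
\]
In particular $\mc H[1]=1/m$. We have
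\begin{equation}\label{regest}
\|\mc H[a]\|_{C^k(J_1\times\T)}\le C_k\|a\|_{k+1},\qquad \|x[a]\|_{C^k(|\bu|\le q_2)}\le C_k\|a\|_{k+3}.
\end{equation}
The first bound follows from \eqref{asym}. On $q_1\le q\le q_2$ the second follows from \eqref{modes} and Lemma \ref{lemmodes}, since by \eqref{hodpolar} each derivative costs one factor $|n|$. On $q\le q_1$ it follows from the Schauder estimates for the Dirichlet problem for $\Psi[a]$.

\subsection{The singular solution}
The point at infinity of the physical plane corresponds to a pole at $\bu=\ui$. Put $\bv=\bu-\ui$.

\begin{lemma}\label{lemsing}
If $|\ui|$ is small, there is a hodograph solution $(x^\sharp,\Psi^\sharp)$ on $\{|\bu|\le q_2\}\setminus\{\ui\}$ such that $\dv (x^\sharp)^\perp=2\pi\delta_{\ui}$ and, for all $k\ge0$,
\[
\Big|\nabla^k\Big((x^\sharp)^\perp-\frac{\bv}{|\bv|^2}\Big)\Big|\le C_k|\ui|\,|\bv|^{-1-k},\qquad
\|\Psi^\sharp-\Psi^0\|_{C^k(q_1\le|\bu|\le q_2)}\le C_k|\ui| .
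\]
\end{lemma}

\begin{proof}
We first work in $|\bu|\le q_1$. The function $E(\bv)=\frac12(\det\sM(\ui))^{1/2}\log(\bv\cdot\sM(\ui)\bv)$ satisfies $\dv(\sM(\ui)^{-1}\nabla E)=2\pi\delta_{\ui}$. The function $\Psi_1(\bv)=\Psi^0(|\bv|)-\log|\bv|$ is smooth. Set
\[
\mathbf f=\big(\sM(\ui+\bv)^{-1}-\sM(\ui)^{-1}\big)\nabla E(\bv)+\sM(\ui+\bv)^{-1}\nabla\Psi_1(\bv).
\]
Regarded as a function of $(\ui,\bv)$, it vanishes for $\ui=0$ and satisfies $|\nabla_{\ui}\nabla^k_{\bv}\mathbf f|\le C_k|\bv|^{-k}$. Hence $|\nabla^k\mathbf f|\le C_k|\ui||\bv|^{-k}$.

Let $\Psi_2\in H^1$ solve $\dv(\sM^{-1}\nabla\Psi_2)=-\dv\mathbf f$, with boundary values chosen so that $\Psi^\sharp:=E+\Psi_1+\Psi_2$ equals $\Psi^0(q_1)$ on $|\bu|=q_1$. These boundary values are $O(|\ui|)$ in every $C^k$. By \cite[Theorem 8.16]{GT}, $|\Psi_2|\le C|\ui|$. Rescaled Schauder estimates then give $|\nabla^k\Psi_2|\le C_k|\ui||\bv|^{-k}$. Therefore
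\[
(x^\sharp)^\perp:=\sM^{-1}\nabla\Psi^\sharp=\sM(\ui)^{-1}\nabla E+\mathbf f+\sM^{-1}\nabla\Psi_2
\]
has the stated properties in $|\bu|\le q_1$.

On $q=q_1$ we have $Y^\sharp=0$. Since $\sM$ is symmetric, Green's formula gives
\[
q_1\int_\T\Psi X^\sharp\big|_{q=q_1}\,d\theta=2\pi\Psi(\ui)
\]
for each regular solution $\Psi$. Thus the Fourier coefficients of $X^\sharp$ satisfy $X_0^\sharp(q_1)=1/q_1$ and
\[
|X_n^\sharp(q_1)|=\frac1{q_1}\frac{(m\Phi'_{|n|})(|\ui|)}{(m\Phi_{|n|}')(q_1)}\le C\Big(\frac{|\ui|}{q_1}\Big)^{\max(1,|n|/2)},\qquad n\ne0 .
\]
Here we used the first claim of Lemma \ref{lemmodes} and the fact that $\Phi_1'$ is constant. We continue each Fourier mode to $[q_1,q_2]$ by \eqref{hodpolar}. The zero mode is $X=1/q$, $Y=0$, $\Psi=\Psi^0$. The $n$th mode grows at most by a factor $e^{C|n|}$. For small $|\ui|$ the nonzero modes therefore have a sum which is $O(|\ui|)$ in every $C^k$. The two pieces join smoothly, because \eqref{hodpolar} determines all $q$-derivatives on $q=q_1$.
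\end{proof}

\subsection{Reduction to the wall}
For $\om\in J$ define, on $J_1\times\T$,
\[
\bar H_\om(t)=\frac{m(\om)+q(\om)\big(\Psi^0(t)-\Psi^0(\om)\big)}{m(t)},\qquad
H_\om^\sharp=\bar H_\om+q(\om)\frac{\Psi^\sharp-\Psi^0}m .
\]
The function $\bar H_\om$ represents the background flow with $\kappa=q(\om)$, for which $X=q(\om)/q$. By \eqref{H},
\begin{equation}\label{back}
\bar H_\om(\om)=1,\qquad \p_t\bar H_\om(\om)=0,\qquad \p_t^2\bar H_\om(\om)=1 .
\end{equation}
For $\lambda\in\R$ and real $a\in C^\infty(\T)$, consider the hodograph solution with
\begin{equation}\label{ansatz}
H=(1+\lambda)H_\om^\sharp+\mc H[a],\qquad x=\kappa x^\sharp+x[a],\qquad \kappa=(1+\lambda)q(\om).
\end{equation}
The slip condition on $\p\mc O_h$ will take the form
\begin{equation}\label{reduced}
H(T(\theta),\theta)=h(\theta),\qquad H_t(T(\theta),\theta)=0,
\end{equation}
where $t=T(\theta)$ is the unknown image of the wall. Let $D_T=\{q\btau(\theta):0\le q\le q(T(\theta))\}$.

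\begin{proposition}\label{propred}
\begin{enumerate}[(a)]
\item Suppose that \eqref{reduced} holds with $T\in C^\infty(\T)$, and that
\[
\epsilon=|\lambda|+\|a\|_{13}+\|T-\om\|_{C^2}+|\ui|
\]
is small. Then $x$ is a diffeomorphism of $D_T\setminus\{\ui\}$ onto $\overline\Omega$. Its inverse solves \eqref{euler}--\eqref{bc}, and $\|\bu-\ui-\ub\|_*\le C\epsilon$.
\item Conversely, let $\bu$ be a smooth solution of \eqref{euler}--\eqref{bc} with $\kappa\in I$, and let
\[
\epsilon=\|\bu-\ui-\ub\|_*+\|h-1\|_{C^{11}}+|\ui|
\]
be small. Then $\bu$ is the inverse of a map $x|_{D_T\setminus\{\ui\}}$ of the form \eqref{ansatz}, with $\om=\nu(\kappa)$ and $\lambda=0$. Moreover \eqref{reduced} holds and $\|a\|_{10}+\|T-\om\|_{C^{10}}\le C\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Differentiating the first equation in \eqref{reduced} and using the second, we get $H_\theta=h'$ on $t=T(\theta)$. By \eqref{H}, $X=h$ and $Y=h'$ there. Thus $x$ maps the point of $\p D_T$ with direction $\btau(\theta)$ to $x_h(\theta)$, where $\btau(\theta)$ is tangent to the wall.

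Let $Z(\bu)=\ub(x(\bu))$ and $Z(\ui)=0$. Lemma \ref{lemsing} and \eqref{regest} give
\begin{equation}\label{Z}
|\nabla^j(Z-\bv)|\le C\epsilon|\bv|^{1-j},\qquad 0\le j\le10 .
\end{equation}
Since $D_T$ is convex, $Z$ is bi-Lipschitz on it. Its image is the closed region bounded by the Jordan curve $\ub(\p\mc O_h)$, which is $\ub(\overline\Omega)\cup\{0\}$. So $x$ is a diffeomorphism as claimed, and $\bu=Z^{-1}\circ\ub$ solves \eqref{euler} and the slip condition. The flux of $x^\perp$ through $\p D_T$ is $2\pi\kappa$, which gives the circulation. The map $Z^{-1}-\ui$ satisfies bounds of the form \eqref{Z}. By the chain rule these yield the estimate, and hence the limit at infinity.

(b) The map $\bu\circ\ub^{-1}$, extended by $\ui$ at the origin, has derivative within $C\epsilon$ of the identity on the convex set $\ub(\overline\Omega)\cup\{0\}$. By the slip condition, $\bu(x_h(\theta))$ is a positive multiple of $\btau(\theta)$. Hence $\bu$ maps $\overline\Omega$ diffeomorphically onto $D_T\setminus\{\ui\}$, where $T=\nu(|\bu\circ x_h|)$ and $\|T-\om\|_{C^{10}}\le C\epsilon$.

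The stream function is single valued, and we take $\psi=0$ on the wall. Then the inverse map $x$ and $\Psi=mX-\psi$ form a hodograph solution. On $\p D_T$ we have $H=X=h$, so \eqref{reduced} follows from \eqref{H}. Since $|x|\le C/|\bv|$, we have $\dv x^\perp=2\pi\kappa\delta_{\ui}$. Thus $\Psi-\kappa\Psi^\sharp$ is a distributional solution of the homogeneous elliptic equation near $\ui$, and it is smooth there. Its Fourier modes are regular at $q=0$, so they are multiples of the regular modes of Section 2.2.

The function $W=(H-H_\om^\sharp)/\Lambda$ solves \eqref{wave} for $t\le T(\theta)$. The curve $t=T(\theta)$ is spacelike. By \eqref{back} and \eqref{reduced}, the Cauchy data of $W$ on it are $O(\epsilon)$ in $C^{10}$. We solve the Cauchy problem to extend $W$ smoothly to $J_1\times\T$. Energy estimates give $\|W(t)\|_{10}+\|W_t(t)\|_9\le C\epsilon$. The Fourier coefficients of $W$ have the form $a_nw_{|n|}(t)$ for $t<\min T$, and hence on all of $J_1$. By \eqref{lower}, $a$ is smooth and $\|a\|_{10}\le C\epsilon$.
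\end{proof}

\section{Smooth transonic flows past nearly circular obstacles}

We now solve \eqref{reduced}. Fix $0<\eta\le\min(1,c_0/8)$ and let
\[
\mc A_0=\{\om\in J:\ |\sin n\om|\ge\eta n^{-2}\text{ for all }n\ge1\}.
\]
From now on, constants $C$ and smallness conditions may also depend on $\eta$, while $C_0$ denotes constants depending only on $\gamma$ and $I$. Clearly $|J\setminus\mc A_0|\le C_0\eta$. The letter $\ell$ denotes an absolute integer, which is increased finitely many times and is fixed in Proposition \ref{propF}. Smallness conditions never depend on the Sobolev index $s$.

For a function $f(\xi)$ we write $f_\pm=f(\cdot\pm\om)$. For periodic $f$, $\langle f\rangle$ is the mean and $\Pi_Nf$ is the projection onto the frequencies $|n|\le N$. We put $D=-i\p_\xi$, and $\p^{-1}$ is the Fourier multiplier $1/(in)$, with $\p^{-1}1=0$. If $\om\in\mc A_0$ and $\langle f\rangle=0$, there is a unique $v$ of mean zero with
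\begin{equation}\label{cohom}
v_+-v_-=f,\qquad\text{and}\qquad \|v\|_s\le C\|f\|_{s+2}.
\end{equation}

\subsection{The nonlinear map}
Let $g\in C^\infty(\T)$ be small, with $\langle g\rangle=0$, and let $G(\xi)=\xi+g(\xi)$. We seek the image of the wall as the curve $\Gamma=(t_g,\theta_g)$ given by
\begin{equation}\label{curve}
t_g=\om+\tfrac12(g_+-g_-),\qquad \theta_g=\xi+\tfrac12(g_++g_-),\qquad\text{so that}\quad \theta_g\pm t_g=G_\pm .
\end{equation}
The characteristics are the lines $\theta\pm t=\text{const}$, and the sonic curve is $t=0$. By \eqref{curve}, the characteristic $\theta+t=G(\xi+\om)$ through $\Gamma(\xi)$ is reflected at $t=0$ into a characteristic which meets $\Gamma$ at $\Gamma(\xi+2\om)$. So the return map is the rotation by $2\om$.

For $z=(a,g,\lambda)$, with $H$ given by \eqref{ansatz}, set
\[
F(z,\om)=(F_1,F_2)=\big(H\circ\Gamma-h\circ\theta_g,\ H_t\circ\Gamma\big).
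\]
If $F=0$, then \eqref{reduced} holds with $T=t_g\circ\theta_g^{-1}$. The derivative of $F$ with respect to $a$ consists of the two operators
\[
La=\mc H[a]\circ\Gamma,\qquad L_1a=(\p_t\mc H[a])\circ\Gamma .
\]

\subsection{Inversion of the operator $L$}
For $r\ge0$, let $\fT^r$ be the class of linear operators $\mc T$, depending on $g$ and on $\om\in\mc A_0$, such that for small $\|g\|_\ell$
\[
\|\mc Tf\|_{s+r}\le C_s\big(\|f\|_s+\|g\|_{s+\ell}\|f\|_0\big)\qquad\text{for all real }s\ge0 .
\]
It follows from the definition that $\fT^r\fT^{r'}\subset\fT^{r+r'}$. We call a function $\phi$, depending on $(g,\om)$, a \emph{coefficient} if $\|\phi\|_s\le C_s(1+\|g\|_{s+\ell})$, and a \emph{small coefficient} if $\|\phi\|_s\le C_s\|g\|_{s+\ell}$. By the standard tame estimates \cite{Mos,Ba}, smooth functions of $\om$, $g_\pm$, $g'_\pm$ are coefficients, they are small coefficients if they vanish for $g=0$, and $G^{-1}-\mathrm{id}$ is a small coefficient. Let $\mc Gf=f\circ G$.

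\begin{lemma}\label{lemtame}
Let $\phi$ be a coefficient.
\begin{enumerate}[(i)]
\item Multiplication by $\phi$ and the operators $\mc G^{\pm1}$ belong to $\fT^0$.
\item The operators $[\sgn D,\phi]$, $\ \mc G(\sgn D)\mc G^{-1}-\sgn D$ and $\mc G\p^{-1}\mc G^{-1}-G'\p^{-1}$ belong to $\fT^2$.
\item If $\mc T\in\fT^r$, $r>0$, and $\|\mc T\|_{L^2\to L^2}\le\frac12$, then $(1+\mc T)^{-1}\in\fT^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On a torus of dimension one or two, Young's inequality for Fourier series gives
\[
\|\phi f\|_s\le C_s(\|\phi\|_2\|f\|_s+\|\phi\|_{s+2}\|f\|_0).
\]
In the same dimensions, for small $\|g\|_3$,
\begin{equation}\label{comp}
\|f\circ(\mathrm{id}+g)\|_s\le C_s(\|f\|_s+\|g\|_{s+3}\|f\|_0).
\end{equation}
For $0\le s\le1$ this follows by a change of variables and interpolation. The step from $s$ to $s+1$ uses the chain rule, the product estimate and the inequality $\|f\|_1\|g\|_{s+3}\le\|f\|_{s+1}\|g\|_3+\|f\|_0\|g\|_{s+4}$.

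(ii) The kernel of $\sgn D$ is $\frac i{2\pi}\,\mathrm{p.v.}\cot\frac{\xi-\xi'}2$. The first two operators therefore have the kernels
\[
\frac i{2\pi}\big(\phi(\xi')-\phi(\xi)\big)\cot\frac{\xi-\xi'}2,\qquad
-\frac i\pi\,\p_{\xi'}\log\frac{\sin\frac12(G(\xi)-G(\xi'))}{\sin\frac12(\xi-\xi')} .
\]
These are smooth, with $C^k$ norms at most $C_k\|\phi\|_{C^{k+1}}$ and $C_k\|g\|_{C^{k+2}}$. The third operator lies in $\fT^0$. Its composition with $\p_\xi$ is
\[
f\mapsto-G''\p^{-1}f+G'\big(\langle f\rangle-\langle\mc G^{-1}f\rangle\big),
\]
which lies in $\fT^1$.

(iii) The solution of $v=f-\mc Tv$ satisfies $\|v\|_0\le2\|f\|_0$, and it is smooth if $f$ is. Moreover
\[
\|v\|_s\le\|f\|_s+C_s\big(\|v\|_{\max(s-r,0)}+\|g\|_{s+\ell}\|v\|_0\big),
\]
and the intermediate norm is absorbed by interpolation.
\end{proof}

Define
\begin{equation}\label{dn}
\mu(g,\om)=\big\langle(b(t_g)-b(\om))\theta_g'\big\rangle,\qquad
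d_n(g,\om)=w_n(\om)-\frac{\mu(g,\om)}n\sin\Big(n\om+\frac\pi4\Big)\quad(n\ge1),
\end{equation}
and $d_0=w_0(\om)>0$. Let $\mc D$ be the Fourier multiplier with symbol $d_{|n|}$. The numbers $d_n$ are the second family of small divisors, after those in \eqref{cohom}.

\begin{lemma}\label{lemnormal}
Let $\om\in\mc A_0$ and let $\|g\|_\ell$ be small. There are invertible operators $\mc B_1,\mc B_2$, with $\mc B_1^{\pm1},\mc B_2^{\pm1}\in\fT^0$ and $\mc B_21=1$, such that
\[
\mc B_1L\mc B_2=\mc D+\mc R,\qquad \mc R\in\fT^{3/2},\qquad \|\mc Rf\|_{3/2}\le C\|g\|_\ell^{1/18}\|f\|_{1/4}.
\]
All these operators preserve real functions.
\end{lemma}

\begin{proof}
Let $P=e^{i\frac\pi4\sgn D}$ and $U=e^{i\om D}P$. We write $\equiv$ for equality modulo $\fT^{3/2}$.

\emph{Step 1. Splitting into two waves.} By \eqref{asym}, for $n\ne0$,
\[
w_{|n|}(t)e^{in\theta}=\frac12\sum_\pm e^{\pm i\frac\pi4\sgn n}\Big(1\mp\frac{b(t)}{in}\Big)e^{in(\theta\pm t)}+r_{|n|}(t)e^{in\theta}.
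\]
Put $r_0=w_0-1$ and $R_a(t,\theta)=\sum a_nr_{|n|}(t)e^{in\theta}$. Then \eqref{curve} gives
\[
\Lambda(t_g)^{-1}La=\frac12\sum_\pm\Big\{(P^{\pm1}a)\circ G_\pm\mp b(t_g)\,(\p^{-1}P^{\pm1}a)\circ G_\pm\Big\}+R_a\circ\Gamma .
\]

We claim that $a\mapsto R_a\circ\Gamma$ belongs to $\fT^{3/2}$. Let $\varphi(t)$ be a cutoff supported in $J_1$ and equal to $1$ near $J$, and regard $\varphi R_a$ as a function on a two-dimensional torus. By \eqref{asym}, $\|\varphi R_a\|_{H^{s+2}}\le C_s\|a\|_s$, first for integers $s\ge0$ and then for real $s\ge0$ by interpolation. Compose $\varphi R_a$ with the diffeomorphism $(t,\xi)\mapsto(t+t_g(\xi)-\om,\theta_g(\xi))$ and use \eqref{comp}. The trace of the result on $t=\om$ is $R_a\circ\Gamma$, and taking the trace costs half a derivative. This proves the claim.

The operators $P^{\pm1}$ are linear combinations of $1$, $\sgn D$ and the mean. Hence $\mc GP^{\pm1}\mc G^{-1}\equiv P^{\pm1}$ by Lemma \ref{lemtame}. Since $f\circ G_\pm=e^{\pm i\om D}\mc Gf$, the same lemma gives
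\[
\Lambda(t_g)^{-1}L\mc G^{-1}\equiv\frac12\sum_\pm\big\{U^{\pm1}\mp b(t_g)G'_\pm\,U^{\pm1}\p^{-1}\big\}.
\]

\emph{Step 2. Reduction to constant coefficients.} For small coefficients $\phi,\chi$ set
\[
\mc B_1=(1+\phi\p^{-1})\Lambda(t_g)^{-1},\qquad \mc B_2=\mc G^{-1}(1+\chi\p^{-1}).
\]
By Lemma \ref{lemtame} these operators have the required properties, and $U^{\pm1}\chi\equiv\chi_\pm U^{\pm1}$. Therefore
\[
\mc B_1L\mc B_2\equiv\frac12\sum_\pm\Big\{U^{\pm1}+\big(\phi+\chi_\pm\mp b(t_g)G_\pm'\big)U^{\pm1}\p^{-1}\Big\}.
\]
Let $\bar b=b(\om)+\mu=\langle b(t_g)\theta_g'\rangle$. Using \eqref{cohom}, define small coefficients by
\[
\chi_+-\chi_-=2\big(b(t_g)\theta_g'-\bar b\big),\qquad \phi=b(t_g)G_+'-\chi_+-\bar b .
\]
Since $G_+'+G_-'=2\theta_g'$, we get $\phi+\chi_\pm\mp b(t_g)G'_\pm=\mp\bar b$. So $\mc B_1L\mc B_2$ is congruent to the multiplier with symbol
\[
\cos(|n|\om+\pi/4)-\bar b\,|n|^{-1}\sin(|n|\om+\pi/4)=d_{|n|}-r_{|n|}(\om),\qquad n\ne0 .
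\]
Hence $\mc R:=\mc B_1L\mc B_2-\mc D\in\fT^{3/2}$.

\emph{Step 3. Smallness.} For $g=0$ we have $\mc R=0$. Let $\mc W$ be the bounded multiplier with symbol $w_{|n|}(\om)$. The mean value theorem and \eqref{regest} give
\[
\|(\Lambda(t_g)^{-1}L-\mc W)f\|_0+\|(\mc B_2-1)f\|_0+\|\phi\p^{-1}f\|_2+\|(\mc D-\mc W)f\|_0\le C\|g\|_\ell\|f\|_2 ,
\]
and also $\|\phi\p^{-1}\|_{L^2\to L^2}\le C\|g\|_\ell$. Thus $\|\mc Rf\|_0\le C\|g\|_\ell\|f\|_2$. Interpolating with $\|\mc Rf\|_3\le C\|f\|_2$, we get $\|\mc Rf\|_{3/2}\le C\|g\|_\ell^{1/2}\|f\|_2$. Apply this bound to $\Pi_Nf$, and the bound $\|\mc Rf\|_{3/2}\le C\|f\|_0$ to $f-\Pi_Nf$. This gives
\[
\|\mc Rf\|_{3/2}\le C\big(\|g\|_\ell^{1/2}N^2+N^{-1/4}\big)\|f\|_{1/4}.
\]
Now take $N=\|g\|_\ell^{-2/9}$.
\end{proof}

We say that $(g,\om)$ is \emph{$N$-nonresonant} if
\begin{equation}\label{melnikov}
|d_n(g,\om)|\ge\eta n^{-5/4}
\end{equation}
for $1\le n\le N$. Let $\wt{\mc D}$ be obtained from $\mc D$ by replacing $d_n$ with $1$ for each $n\ge1$ at which \eqref{melnikov} fails. Put
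\[
\wt L=\mc B_1^{-1}(\wt{\mc D}+\mc R)\mc B_2^{-1}.
\]
This operator is invertible whenever $\|g\|_\ell$ is small. Indeed, let $\mc J=(1+|D|)^{3/2}$. Then $\wt{\mc D}^{-1}\mc J^{-1}\in\fT^{1/4}$. By Lemma \ref{lemnormal}, the operator $\mc T=\mc J\mc R\wt{\mc D}^{-1}\mc J^{-1}$ belongs to $\fT^{1/4}$ and is small on $L^2$. Since
\[
(\wt{\mc D}+\mc R)^{-1}=\wt{\mc D}^{-1}\mc J^{-1}(1+\mc T)^{-1}\mc J,
\]
Lemma \ref{lemtame}(iii) shows that $\wt L$ is a bijection of $C^\infty(\T)$ and
\begin{equation}\label{Linv}
\|\wt L^{-1}f\|_s\le C_s\big(\|f\|_{s+2}+\|g\|_{s+\ell}\|f\|_2\big).
\end{equation}
Moreover
\begin{equation}\label{Ldiff}
L-\wt L=\mc B_1^{-1}(\mc D-\wt{\mc D})\mc B_2^{-1}.
\end{equation}
In particular $\wt L1=L1$.

\subsection{The linearized problem}
For $z=(a,g,\lambda)$ write
\[
\|z\|_s=\|a\|_s+\|g\|_s+|\lambda|,\qquad \ve_s=\|h-1\|_s+|\ui|,\qquad [z]_s=\|z\|_s+\ve_s .
\]
Both $z$ and the increments $y=(\dot a,\dot g,\dot\lambda)$ are smooth and real, and their second components have mean zero. From here on $s$ and $j$ are nonnegative integers.

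\begin{proposition}\label{propF}
There is an absolute integer $\ell\ge13$ with the following property. Let $\om\in\mc A_0$, $\om'\in J$, and let $[z]_\ell$ be small. Then there are a linear operator $\mc L$ and an invertible linear operator $\wt{\mc L}$, depending on $(z,\om)$, such that
\begin{gather}
\|F(z,\om)\|_s\le C_s[z]_{s+\ell},\qquad \|F(z,\om)-F(z,\om')\|_7\le C[z]_\ell|\om-\om'|,\qquad \|\mc Ly\|_7\le C\|y\|_\ell,\label{F1}\\
\|F(z+y,\om)-F(z,\om)-\mc Ly\|_7\le C\|y\|_\ell\big(\|y\|_\ell+\|F(z,\om)\|_\ell\big)\quad\text{for small }\|y\|_\ell,\label{F2}\\
\|\wt{\mc L}^{-1}f\|_s\le C_s\big(\|f\|_{s+7}+[z]_{s+\ell}\|f\|_7\big).\label{F3}
\end{gather}
If $(g,\om)$ is $N$-nonresonant, then also
\begin{equation}\label{F4}
\|(\mc L-\wt{\mc L})y\|_7\le C_jN^{-j}\big(\|y\|_{j+\ell}+[z]_{j+\ell}\|y\|_0\big).
\end{equation}
\end{proposition}

\begin{proof}
We use the chain rule estimate $\|f\circ\Gamma\|_{C^s}\le C_s(\|f\|_{C^s}+\|g\|_{C^s}\|f\|_{C^1})$. Together with \eqref{regest} it gives
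\begin{equation}\label{L1}
\|La\|_s+\|L_1a\|_s\le C_s\big(\|a\|_{s+2}+\|g\|_{s+1}\|a\|_3\big).
\end{equation}
Write $H-h=(\bar H_\om-1)+\hat H$. By Lemma \ref{lemsing} and \eqref{regest}, $\|\hat H\|_{C^k}+\|\p_\om\hat H\|_{C^k}\le C_k[z]_{k+1}$. The contribution of $\bar H_\om-1$ to $F$ is a smooth function of $(\om,t_g-\om)$, which by \eqref{back} vanishes when $t_g=\om$. The first two bounds in \eqref{F1} follow. Since $H$ is affine in $(a,\lambda)$ and $\Gamma$ is affine in $g$, the chain rule also gives $\|D_z^2F[y,y]\|_7\le C\|y\|_\ell^2$.

To compute $D_zF$, write $\dot g=G'v$. By \eqref{curve}, the variation $(\dot t,\dot\theta)$ of $\Gamma$ satisfies $\dot\theta\pm\dot t=G'_\pm v_\pm$. Hence
\[
(\dot t,\dot\theta)=\alpha_1\Gamma'+\alpha_2\,(1,0),\qquad \alpha_1=\frac{\dot\theta}{\theta_g'},\qquad \alpha_2=\frac{G_+'G_-'}{G_+'+G_-'}(v_+-v_-).
\]
It follows that $D_zF\,y=\mc Ly+(\alpha_1F_1'+\alpha_2F_2,\ \alpha_1F_2')$, where
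\[
\mc Ly=\Big(L\dot a+\dot\lambda\,H_\om^\sharp\circ\Gamma,\ \ L_1\dot a+\dot\lambda\,(\p_tH_\om^\sharp)\circ\Gamma+Q\,(v_+-v_-)\Big),\qquad
Q=\frac{G_+'G_-'}{G_+'+G_-'}\,H_{tt}\circ\Gamma .
\]
This proves \eqref{F2} and the last bound in \eqref{F1}. Define $\wt{\mc L}$ by replacing $L$ with $\wt L$ in the first component. In the $N$-nonresonant case, the bounded multiplier $\mc D-\wt{\mc D}$ vanishes for $|n|\le N$. So \eqref{F4} follows from \eqref{Ldiff}.

The equation $\wt{\mc L}y=(f_1,f_2)$ is equivalent to
\begin{align}
\dot a&=\wt L^{-1}\big(f_1-\dot\lambda\,H_\om^\sharp\circ\Gamma\big),\label{sol1}\\
v_+-v_-&=Q^{-1}\big(f_2-L_1\wt L^{-1}f_1-\dot\lambda S\big),\qquad S=(\p_tH_\om^\sharp)\circ\Gamma-L_1\wt L^{-1}(H_\om^\sharp\circ\Gamma).\label{sol2}
\end{align}
By \eqref{back}, $\|Q-\frac12\|_s\le C_s[z]_{s+\ell}$. To evaluate $S$, let $a_*$ be the constant function $m(\om)$. Then $\wt La_*=La_*=m(\om)/m(t_g)$, and so $\|H_\om^\sharp\circ\Gamma-\wt La_*\|_s\le C_s[z]_{s+\ell}$. Also $L_1a_*=m(\om)\beta(t_g)/m(t_g)$, because $m_t=-\beta m$. By \eqref{back}, \eqref{Linv} and \eqref{L1},
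\[
\|S+\beta(\om)\|_s\le C_s[z]_{s+\ell}.
\]
Thus $\langle S/Q\rangle$ is close to $-2\beta(\om)$, which is bounded away from zero on $J$. Exactly one value of $\dot\lambda$ makes the right side of \eqref{sol2} have mean zero. Then \eqref{cohom} determines $v$ up to a constant, the condition $\langle G'v\rangle=0$ fixes this constant, and \eqref{sol1} gives $\dot a$. The estimates \eqref{Linv}, \eqref{L1} and \eqref{cohom} lose at most $2$, $3$ and $2$ derivatives. This proves \eqref{F3}.
\end{proof}

\subsection{The iteration}
We now fix $\ell$ and set $k_0=23\ell$, so that $\ve_{23\ell}\le C\ve$. Let $N_k=2^{(3/2)^k}$ and $z_0=0$. Given $z_k(\om)$ for $\om\in\mc A_k$, with second component $g_k(\om)$, define
\[
\mc A_{k+1}=\big\{\om\in\mc A_k:\ |d_n(g_k(\om),\om)|\ge(1+2^{-k})\eta n^{-5/4}\ \text{ for }1\le n\le N_k\big\}.
\]
For $\om\in\mc A_{k+1}$, with $\wt{\mc L}$ taken at $(z_k,\om)$, put
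\[
\hat y_k=-\wt{\mc L}^{-1}F(z_k,\om),\qquad y_k=\Pi_{N_k}\hat y_k,\qquad z_{k+1}=z_k+y_k .
\]
Here $\Pi_N$ leaves the scalar component unchanged.

\begin{lemma}\label{lemiter}
If $\ve$ is small, the iteration is well defined, and
\begin{equation}\label{iter}
[z_k]_{3\ell}\le C\ve,\qquad [z_k]_{23\ell}\le C\ve N_k^{5\ell},\qquad \|F(z_k,\om)\|_{2\ell}\le C\ve N_k^{-8\ell},\qquad \|y_k\|_{3\ell}\le C\ve N_k^{-6\ell}.
\end{equation}
For $\om\in\mc A_\infty=\bigcap_k\mc A_k$, the sequence $z_k(\om)$ converges in $C^\infty$ to a zero $z(\om)$ of $F(\cdot,\om)$.
\end{lemma}

\begin{proof}
We omit $\om$, and set $e_k=\|F(z_k)\|_7$. We prove by induction that $[z_k]_{3\ell}$ is small and that
\begin{equation}\label{ind}
e_k\le K\ve N_k^{-10\ell}
\end{equation}
for a constant $K\ge1$. For $k=0$ this follows from \eqref{F1}. Assume that it holds up to $k$. The constants below do not depend on $K$.

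By \eqref{F1} and \eqref{F3}, $\|\hat y_i\|_s\le C_s[z_i]_{s+2\ell}$ for $i\le k$. Hence $[z_{i+1}]_s\le C_sN_i^{2\ell}[z_i]_s$ for $s\ge2\ell$. Since $\prod_{i<k}N_i\le N_k^2$, and $N_k$ grows faster than any geometric sequence,
\begin{equation}\label{high}
[z_k]_s\le C_sN_k^{5\ell}\ve_s,\qquad s\ge2\ell .
\end{equation}
Splitting $F(z_k)$ at frequency $N_k$ and using \eqref{F1} and \eqref{high}, we get
\begin{equation}\label{mid}
\|F(z_k)\|_{2\ell}\le CN_k^{2\ell}e_k+C_jN_k^{5\ell-j}\ve_{j+3\ell}.
\end{equation}
With $j=20\ell$ this gives $\|F(z_k)\|_{2\ell}\le CK\ve N_k^{-8\ell}$. By \eqref{F3}, $\|y_k\|_\ell\le C\|F(z_k)\|_{2\ell}$. Therefore $\|y_k\|_{3\ell}\le CK\ve N_k^{-6\ell}$, and summation gives $[z_{k+1}]_{3\ell}\le CK\ve$.

Next,
\[
F(z_{k+1})=\big\{F(z_k+y_k)-F(z_k)-\mc Ly_k\big\}+\mc L(y_k-\hat y_k)+(\mc L-\wt{\mc L})\hat y_k .
\]
The pair $(g_k,\om)$ is $N_k$-nonresonant. So \eqref{F1}, \eqref{F2}, \eqref{F4} and \eqref{high} yield
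\begin{equation}\label{next}
e_{k+1}\le C\|F(z_k)\|_{2\ell}^2+C_jN_k^{5\ell-j}\ve_{j+3\ell}.
\end{equation}
For $j=20\ell$ the right side is at most $C(K^2\ve+1)\ve N_{k+1}^{-10\ell}$. Choosing first $K$ large and then $\ve$ small closes the induction and proves \eqref{iter}.

Let $\om\in\mc A_\infty$, and suppose that $e_k=O(N_k^{-\alpha})$ for some $\alpha\ge10\ell$. All $\ve_s$ are finite, so \eqref{mid} and \eqref{next} with large $j$ give
\[
e_{k+1}=O(N_k^{4\ell-2\alpha})=O\big(N_{k+1}^{-\alpha-2\ell/3}\big).
\]
Thus $e_k$ decays faster than every power of $N_k$. By \eqref{mid}, so does $\|y_k\|_s\le C_sN_k^s\|F(z_k)\|_{2\ell}$, for each $s$. The convergence follows.
\end{proof}

\subsection{The set of admissible parameters}
We do not differentiate the iteration with respect to $\om$. The dependence on $\om$ is recovered afterwards from the equation.

\begin{lemma}\label{lemmeas}
If $\ve$ is small, then
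\begin{equation}\label{lip}
\|z_k(\om)-z_k(\om')\|_0\le C\ve\big(|\om-\om'|+N_k^{-3}\big),\qquad\om,\om'\in\mc A_k .
\end{equation}
Moreover, $\mc A_\infty$ contains a compact set $\mc A$ with $|J\setminus\mc A|\le C_0\eta$.
\end{lemma}

\begin{proof}
From \eqref{dn} we obtain, with an integration by parts for the last bound,
\begin{equation}\label{mu}
|\mu|+|\p_\om\mu|\le C\|g\|_3,\qquad |D_g\mu\,\dot g|\le C\|\dot g\|_0 .
\end{equation}
Let $k\ge1$ and $\om\in\mc A_k$. By \eqref{iter} and \eqref{mu},
\[
|d_n(g_k,\om)-d_n(g_{k-1},\om)|\le C\ve N_{k-1}^{-6\ell}\le2^{-k}\eta N_{k-1}^{-5/4}.
\]
Hence
\begin{equation}\label{keep}
|d_n(g_k,\om)|\ge(1+2^{-k})\eta n^{-5/4}\qquad\text{for }1\le n\le N_{k-1}.
\end{equation}

The bound \eqref{lip} is trivial for $k=0$. For $k\ge1$ put $z=z_k(\om)$, $z'=z_k(\om')$ and $y=z'-z$. With the operators taken at $(z,\om)$,
\begin{align*}
\wt{\mc L}y={}&(\wt{\mc L}-\mc L)y-\big\{F(z',\om)-F(z,\om)-\mc Ly\big\}\\
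&+\big\{F(z',\om)-F(z',\om')\big\}+F(z',\om')-F(z,\om).
\end{align*}
By \eqref{keep} we may use \eqref{F4} with $N=N_{k-1}=N_k^{2/3}$ and $j=21\ell$. It bounds the first term by $C\ve N_k^{-9\ell}$ in $H^7$. For the other terms we use \eqref{F1}, \eqref{F2} and \eqref{iter}. Then \eqref{F3} with $s=0$ gives
\[
\|y\|_0\le C\|y\|_\ell^2+C\ve\big(|\om-\om'|+N_k^{-8\ell}\big).
\]
Since $\|y\|_\ell^2\le C\|y\|_0\|y\|_{2\ell}\le C\ve\|y\|_0$, this proves \eqref{lip}.

For $n\ge1$, let $k$ be the least index with $N_k\ge n$, and let
\[
\mc E_n=\big\{\om\in\mc A_k:\ |d_n(g_k(\om),\om)|<2\eta n^{-5/4}\big\}.
\]
By \eqref{keep}, $\mc A_0\setminus\mc A_\infty\subset\bigcup_n\mc E_n$. On $\mc E_n$ we have $|w_n|\le2\eta+C\ve\le c_0/2$. By \eqref{lower}, $|\p_tw_n|\ge c_0n/2$ on the set $\{\om\in J:|w_n(\om)|\le c_0/2\}$. Between two components of this set $\p_tw_n$ has a zero, and $|\p_t^2w_n|\le C_0n^2$. So there are at most $C_0n$ components.

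Let $\om,\om'\in\mc E_n$ lie in the same component. Then \eqref{dn}, \eqref{lip} and \eqref{mu} give
\[
\frac{c_0n}2|\om-\om'|\le|w_n(\om)-w_n(\om')|\le4\eta n^{-5/4}+C\ve\big(|\om-\om'|+n^{-3}\big).
\]
For small $\ve$ it follows that $|\om-\om'|\le C_0\eta n^{-9/4}$. Thus $\mc E_n$ is covered by open intervals of total length at most $C_0\eta n^{-5/4}$. We obtain $\mc A$ by removing all these intervals from the compact set $\mc A_0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Let $\om\in\mc A$ and $z(\om)=(a,g,\lambda)$. By Lemma \ref{lemiter}, $z(\om)$ is smooth, $\|z(\om)\|_{3\ell}\le C\ve$, and \eqref{reduced} holds with $T=t_g\circ\theta_g^{-1}$. Proposition \ref{propred}(a) gives a smooth solution of \eqref{euler}--\eqref{bc} satisfying \eqref{mainest}, with
\[
\kappa=\kappa(\om)=(1+\lambda(\om))q(\om).
\]
Its sonic set is the image of the circle $|\bu|=q_c$ under the diffeomorphism $x$. The images of $D_T\cap\{q>q_c\}$ and of $\{q<q_c\}\setminus\{\ui\}$ are the supersonic and subsonic regions described in the theorem.

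\emph{Measure.} Letting $k\to\infty$ in \eqref{lip}, we find $|\lambda(\om)-\lambda(\om')|\le C\ve|\om-\om'|$ on $\mc A$. Hence $\kappa(\cdot)$ is continuous on $\mc A$, and
\[
|\kappa(\om)-q(\om)|\le C\ve,\qquad |\kappa(\om)-\kappa(\om')|\ge(1-C\ve)|q(\om)-q(\om')| .
\]
The compact set $\mc C=I\cap\kappa(\mc A)$ therefore satisfies
\[
|\mc C|\ge(1-C\ve)|q(\mc A)|-C\ve\ge|I|-C_0\eta-C\ve .
\]
We choose first $\eta$ and then $\ve_0$ so that $|I\setminus\mc C|\le\delta$.

\emph{Uniqueness.} Let $\kappa=\kappa(\om)\in\mc C$, and let $(H,T)$ belong to the solution just constructed. Let $\bu^1$ be another smooth solution with $\|\bu^1-\ui-\ub\|_*\le\delta_0$, and let $(H^1,T^1)$ be given by Proposition \ref{propred}(b). Both hodograph solutions have the singular part $\kappa\Psi^\sharp$. Hence $H^1-H=\mc H[\hat a]$ for a smooth $\hat a$, and
\[
\|\hat a\|_{10}+\|T^1-T\|_{C^{10}}\le C(\delta_0+\ve).
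\]
We apply Taylor's formula to $H^1$ at $t=T^1(\theta)$, and use \eqref{reduced} for both solutions:
\[
\mc H[\hat a](T,\theta)=H^1(T,\theta)-h=Q_1(T-T^1)^2,\qquad \p_t\mc H[\hat a](T,\theta)=H^1_t(T,\theta)=Q_2(T-T^1).
\]
Here $Q_1,Q_2$ are bounded in $C^2(\T)$, and $Q_2\ge\frac12$ by \eqref{back}. Thus $\|L\hat a\|_2\le C\|L_1\hat a\|_2^2$. Passing to the limit in \eqref{keep}, we see that \eqref{melnikov} holds for all $n$, so $L=\wt L$. By \eqref{Linv} and \eqref{L1},
\[
\|\hat a\|_0\le C\|L\hat a\|_2\le C\|\hat a\|_4^2\le C\|\hat a\|_0\|\hat a\|_8\le C(\delta_0+\ve)\|\hat a\|_0 .
\]
For small $\delta_0$ and $\ve_0$ this forces $\hat a=0$. Then $T^1=T$ and $\bu^1=\bu$. Finally, we decrease $\ve_0$ so that the right side of \eqref{mainest} is at most $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
Consider the set of $\kappa\in(q_c,\hat q)$ such that $\Phi_n'(\kappa)=0$ for some $n\ge2$. It is countable, and it is dense by \eqref{asym}, applied on each compact interval. Fix such $\kappa$ and $n$, choose $I\ni\kappa$, and put $\om=\nu(\kappa)$, so that $w_n(\om)=0$. Constants may now depend on $n$.

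Let $\bu$ be a smooth solution for $h=1+\epsilon\cos n\theta$ and $\ui=0$, and suppose that $\epsilon$ and $d=\|\bu-\ub\|_*$ are small. By Proposition \ref{propred}(b), $H=\bar H_\om+\mc H[a]$ satisfies \eqref{reduced}, with $\|a\|_{10}+\|T-\om\|_{C^0}\le C(d+\epsilon)$. Taylor's formula at $t=T(\theta)$ gives
\[
|H(\om,\theta)-h(\theta)|\le C(d+\epsilon)^2 .
\]
The $n$th Fourier coefficient of $H(\om,\cdot)$ is $\Lambda(\om)a_nw_n(\om)=0$, while that of $h$ is $\epsilon/2$. Hence $\epsilon\le C(d+\epsilon)^2$. This excludes $d\le c_1\sqrt\epsilon$ when $c_1$ and $\epsilon$ are small.
\end{proof}

\end{document}
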